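\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\step}[1]{\par\smallskip\noindent\textit{\textbf{Step #1.}}\ }
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\PP}{\mathscr P}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sA}{\mathsf A}
\newcommand{\op}{\boldsymbol\rho}
\newcommand{\gam}{\boldsymbol\gamma}
\newcommand{\opp}{\boldsymbol p}
\newcommand{\init}{\mathrm{in}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
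\newcommand{\Wh}{W_{2,\hbar}}
\newcommand{\ip}[2]{(#1\,|\,#2)}
\newcommand{\wt}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|_Q}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[Hartree to Vlasov Equation for Large Data]{Global Semiclassical Limit from Hartree to Vlasov Equation for Large Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hartree equation in dimension $d\geq3$ propagates all velocity moments of order $n\geq 2$, globally in time and uniformly in the Planck constant, \textbf{without any smallness assumption}. The result covers the potentials $\pm|x|^{-a}$ for all $a\in(0,2)$, and it is false for attractive potentials with $a=2$. For the Coulomb and gravitational potentials in dimension $3$, it yields a polynomial bound on the spatial density and a quantitative semiclassical limit for all times. The main tool is a quantum version of Serre's compensated integrability.
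\end{abstract}

\maketitle
\renewcommand{\contentsname}{Table of Contents}
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In the mean-field regime, classical particles with pair potential $K$ are described by a density $f(t,x,\xi)$ solving
\begin{equation}\label{eq:V}\tag{Vlasov}
\partial_tf+\xi\cdot\nabla_xf+E_f\cdot\nabla_\xi f=0,
\end{equation}
where $E_f=-\nabla K*\rho_f$ and $\rho_f=\int_{\R^d}f\dd\xi$. Quantum particles are described by a density operator $\op(t)$ on $L^2(\R^d)$ solving
\begin{equation}\label{eq:H}\tag{Hartree}
i\hbar\,\partial_t\op=[H_0+V,\op].
\end{equation}
Here $H_0=|\opp|^2/2$ with $\opp=-i\hbar\nabla$, the potential is $V=K*\rho$, and $\rho(x)=\op(x,x)$.

Weak convergence of the second equation to the first as $\hbar\to0$ goes back to Lions and Paul \cite{LPa} and Markowich and Mauser \cite{MM}. Golse and Paul \cite{GP} obtained a rate in a Wasserstein pseudo-distance for Lipschitz forces. Their method was extended to the Coulomb potential in \cite{L19} and sharpened in \cite{IL}. These extensions apply as long as $\rho$ is bounded uniformly in $\hbar$, which in turn relies on bounds for the velocity moments $M_n=\Tr(|\opp|^n\op)$. Rates in Schatten norms hold for all times \cite{LS,CLS23}, but they require a solution of the \ref{eq:V} equation with Sobolev regularity.

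For the Vlasov--Poisson equation in dimension $3$, moments are propagated for large data, by the works of Lions and Perthame \cite{LPe} and Pallard \cite{Pal}. Much less is known for the \ref{eq:H} equation uniformly in $\hbar$. Take $d=3$ and $K=\pm|x|^{-a}$. For large data, moments are propagated globally up to $a=4/5$, and only locally in time for $a=1$ \cite{L19}; see also \cite{CLS22} for the Hartree--Fock equation with $a<1/2$. Lafleche \cite{L21} obtained global bounds for $1<a<8/7$, and for screened Coulomb potentials, when a space moment of the initial datum is small. For small data, uniform dispersive estimates were then proved by Hadama and Hong \cite{HH1,HH2} for $1<a<5/3$, and by Hadama \cite{Ha} for $a=1$. The Coulomb case with large data is stated as an open problem by Iacobelli and Lafleche \cite[Section~1.3]{IL}.

Here we solve this problem, and more generally we treat the whole range $0<a<2$. The starting point is Serre's compensated integrability \cite{Se18,Se19}, which gives space-time estimates for positive tensors with integrable divergence. Wang \cite{W} recently used it to propagate moments for the classical Vlasov--Poisson equation (see also \cite{CY}). It does not apply to the \ref{eq:H} equation, because the quantum stress tensor is not positive. We show that the quantum part of this tensor nevertheless has the right sign when it is tested against the Hessian of an optimal transport potential. The resulting estimate, Proposition~\ref{prop:CI}, is a Lieb--Thirring type improvement of the interaction Morawetz inequality of \cite{CKSTT}. We apply it to each dyadic shell of momenta, and we reach all $a<2$ with a normal form correction in the spirit of \cite{Sh,CKSTT2}.

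\subsection{Main results}

We use the normalization of \cite{L21}. Let $\hbar\in(0,1]$, $h=2\pi\hbar$ and $\wt t=\sqrt{1+|t|^2}$, and let $r'$ be the conjugate exponent of $r$. We write $\PP$ for the set of nonnegative operators of trace one, and
\[
\|\op\|_{\cL^r}=h^{-d/r'}\|\op\|_r,
\]
where $\|\cdot\|_r$ is the Schatten norm. We assume that $K$ is real and even, and that for some $\fb\in[\frac d3,\frac d2]$,
\begin{equation}\label{eq:K}
\nabla K\in L^\fb+L^\infty,\qquad K\in L^{\fb^*}+L^\infty,\qquad\text{where }\frac1{\fb^*}=\frac1\fb-\frac1d.
\end{equation}
By a solution we mean the unique solution of finite energy, see Section~\ref{sec:prelim}.

\begin{theorem}\label{th:moments}
Let $d\geq3$, assume \eqref{eq:K}, and let $n\geq2$ be a real number. Let $\op^\init\in\PP$ satisfy
\[
\|\op^\init\|_{\cL^{\fb'}}+\Tr(|\opp|^n\op^\init)\leq C_0.
\]
Then the solution of the \ref{eq:H} equation is global and, for all $t\geq0$,
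\begin{align}
\Tr(|\opp|^n\op(t))&\leq C\wt t^{c_n},\label{eq:Mn}\\
\int_t^{t+1}\|\rho(s)\|_{L^{(2\fb)'}}^2\dd s&\leq C.\label{eq:L2}
\end{align}
The exponent $c_n$ depends only on $n$. The constant $C$ depends only on $d$, $\fb$, $K$, $n$ and $C_0$, and not on $\hbar$.
\end{theorem}

\begin{remark}
The choice $\fb=d/3$ covers $K=\pm|x|^{-a}$ for all $a\in(0,2)$. In dimension $3$, the condition on the force is then just $\nabla K\in L^1+L^\infty$.

Theorem~2 of \cite{L21} assumes $\op^\init\in\cL^r$ with $r\geq d'$, and $\nabla K\in L^{\mathfrak c,\infty}$ with $\max(\frac d3,\frac{4r'+d}5)<\mathfrak c<\frac d2$. For even $K$, this implies our hypotheses with $\fb=\max(\frac d3,r')$. Hence the polynomial bound on $M_n$ in that theorem holds with no condition on the space moments. The same is true of the semiclassical limit in \cite[Theorem~5]{L21}, whose proof uses smallness only through this bound.
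\end{remark}

\begin{remark}
The range $a<2$ is optimal when no sign is imposed on $K$. Let $K=-\kappa|x|^{-2}$, and let $\op^\init$ be the Toeplitz operator (see Section~\ref{sec:classical}) of a smooth compactly supported probability density. For $\kappa$ large, the energy $\mathcal E$ is at most $-1$ for all $\hbar\leq1$. The virial identity $\frac{\mathrm d^2}{\mathrm dt^2}\Tr(|x|^2\op)=4\mathcal E$ then forces $M_2$ to blow up before a time independent of $\hbar$, as in \cite{Gl}.

The time decay of $\rho$ proved in \cite{L21} has no analogue in our setting, since attractive potentials can have stationary states. We have not tried to optimize $c_n$.
\end{remark}

Letting $\hbar\to0$ gives a classical statement, which seems to be new for potentials more singular than the Coulomb one.

\begin{prop}\label{prop:classical}
Let $d\geq3$, $n\geq2$ and assume \eqref{eq:K}. Let $f^\init$ be a bounded probability density with $\iint|\xi|^nf^\init<\infty$. Then the \ref{eq:V} equation has a global weak solution $f\geq0$ such that $\iint|\xi|^nf(t)\leq C\wt t^{c_n}$.
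\end{prop}

We turn to the semiclassical limit. Following \cite{GP}, a coupling of $f$ and $\op$ is a family of nonnegative operators $\gam(z)$ on $L^2(\R^d_y)$, indexed by $z=(x,\xi)$, with $\Tr\gam(z)=f(z)$ and $\int\gam(z)\dd z=\op$. One sets
\[
\Wh(f,\op)^2=\inf_{\gam}\int_{\R^{2d}}\Tr\big((|x-y|^2+|\xi-\opp|^2)\gam(z)\big)\dd z.
\]
By \cite[Theorem~2.4]{GP}, $\Wh(f,\op)^2\geq d\hbar$, and the Husimi transform $\tilde f_\hbar$ of $\op$ satisfies $W_2(f,\tilde f_\hbar)^2\leq\Wh(f,\op)^2+d\hbar$.

The next theorem covers the Coulomb, gravitational and Yukawa potentials.

\begin{theorem}\label{th:limit}
Let $d=3$ and $K=\mu*|x|^{-1}$, where $\mu$ is an even finite signed measure. Let $n>6$ and $\alpha>3$. Assume that $\op^\init\in\PP$ and the probability density $f^\init$ satisfy
\[
\op^\init\leq C_0h^3\wt\opp^{-\alpha},\qquad f^\init\leq C_0\wt\xi^{-\alpha},\qquad\Tr(|\opp|^n\op^\init)+\iint|\xi|^nf^\init\leq C_0.
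\]
Let $\op$ and $f$ be the solutions constructed in Theorem~\ref{th:moments} and Proposition~\ref{prop:classical}. There are constants $C$ and $c$, independent of $\hbar$, such that for all $t\geq0$,
\begin{equation}\label{eq:rho}
\|\rho(t)\|_{L^\infty}+\|\rho_f(t)\|_{L^\infty}\leq C\wt t^c.
\end{equation}
Moreover, if $\delta:=\Wh(f^\init,\op^\init)$ is finite, then
\begin{equation}\label{eq:rate}
\Wh(f(t),\op(t))\leq\delta\,\exp\Big(C\wt t^c\sqrt{1+\ln_+(1/\delta)}\Big).
\end{equation}
If in addition $\nabla E_f\in L^1_{\rm loc}(\R_+,L^\infty)$, then
\begin{equation}\label{eq:rate2}
\Wh(f(t),\op(t))\leq\delta\,\exp\Big(C\wt t^c+\int_0^t\|\nabla E_f\|_{L^\infty}\Big).
\end{equation}
\end{theorem}

\begin{remark}
If $\op^\init$ is the Toeplitz operator of $f^\init$, then $\delta=\sqrt{3\hbar}$. With no regularity assumption on $f^\init$, we thus get the rate $\hbar^{1/2-o(1)}$ up to times $|\ln\hbar|^\kappa$, for any $\kappa<1/(2c)$. For a Lipschitz field $E_f$, we get the optimal rate $\sqrt\hbar$ on every bounded time interval.

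The passage from \eqref{eq:rho} to \eqref{eq:rate} is the argument of \cite{Ia,IL}. What is new is that \eqref{eq:rho} holds for all times. It is also obtained under the classical condition $n>6$, whereas the local bound of \cite{L19} needs $n=16$.
\end{remark}

\section{Compensated Integrability}

We work with functions $X=(X_j)_{j\in\mathbb N}$ from $\R^d$ to $\ell^2(\mathbb N,\mathbb C)$, and with the pointwise real scalar product $\ip XY=\operatorname{Re}\sum_j\overline{X_j}Y_j$. We set
\[
\gam_X=\sum_j|X_j\rangle\langle X_j|,\qquad\rho_X=|X|^2,\qquad J_X=\ip X{\opp X},\qquad(S_X)_{ab}=\ip{\opp_aX}{\opp_bX}.
\]
We say that $X$ has momenta in a set $\Omega$ if $\mathbf 1_\Omega(\opp)X=X$. We fix a smooth radial nonincreasing function $\chi$ with $\chi(\xi)=1$ for $|\xi|\leq1$ and $\chi(\xi)=0$ for $|\xi|\geq2$.

When $X$ depends on time, we define the mass source $\sigma$ and the force $F$ by
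\begin{equation}\label{eq:laws}
\partial_t\rho_X+\dv J_X=\sigma,\qquad\partial_tJ_X+\dv\Big(S_X-\frac{\hbar^2}4\nabla^2\rho_X\Big)=F.
\end{equation}
Both vanish if $i\hbar\,\partial_tX=H_0X$.

\begin{prop}\label{prop:CI}
Let $d\geq3$, $r\in(1,\infty]$ and $q'=(2r'+d+1)/3$. Let $I=[t_0,t_1]$, and let $X\in C^1(I,L^2)$ have momenta in $\{|\xi|\leq2Q\}$. Set
\[
\fm=\|X(t_0)\|_{L^2}^2+\|\sigma\|_{L^1(I\times\R^d)}+Q^{-1}\|F\|_{L^1(I\times\R^d)}.
\]
Then
\[
\int_I\|\rho_X\|_{L^q}^{3q'/d}\dd t\leq C_{d,r}\,Q\,\fm^{1+1/d}\,\sup_I\|\gam_X\|_{\cL^r}^{2r'/d}.
\]
\end{prop}

For $d=3$ and $r=\infty$, the left-hand side is $\iint\rho_X^2\dd x\dd t$.

The proof needs two lemmas. For a smooth field $\Phi$ of positive definite matrices, let
\[
G=\sum_{a,b}\Phi_{ab}\tr(\Phi^{-1}\partial_a\Phi\,\Phi^{-1}\partial_b\Phi)=\sum_e\tr(B_e^2),\qquad B_e=\Phi^{-1/2}(\partial_e\Phi)\Phi^{-1/2},
\]
where $e$ runs over the columns of $\Phi^{1/2}$. The first lemma is a variant of a classical computation for the Monge--Amp\`ere equation; see \cite{Ko} for closely related identities.

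\begin{lem}\label{lem:Bohm}
Let $\varphi$ be a smooth function on a flat torus $\TT$ such that $\Phi=\mathrm{Id}+\nabla^2\varphi>0$, and let $\varrho=\det\Phi$. Then
\[
|\Phi^{1/2}\nabla\ln\varrho|^2\leq d\,G\qquad\text{and}\qquad-\int_\TT\varrho\,\Phi:\nabla^2\ln\varrho\geq\int_\TT\varrho\,G.
\]
\end{lem}

\begin{proof}
The first inequality follows from $\partial_e\ln\varrho=\tr B_e$. Since $\Phi$ is a Hessian,
\[
\partial_a\partial_b\ln\varrho=\Phi^{-1}:\nabla^2\Phi_{ab}-\tr(\Phi^{-1}\partial_a\Phi\,\Phi^{-1}\partial_b\Phi),
\]
and the cofactor matrix $\varrho\,\Phi^{-1}$ is divergence free. An integration by parts gives
\[
-\int_\TT\varrho\,\Phi:\nabla^2\ln\varrho=\int_\TT\varrho\,G+\sum_{a,b}\int_\TT\varrho\,|\Phi^{-1/2}\nabla\Phi_{ab}|^2.\qedhere
\]
\end{proof}

The quantity $G$ is exactly what is needed to freeze the coefficients in a Lieb--Thirring inequality.

\begin{lem}\label{lem:LT}
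Let $\Phi>0$ and $u:\R^d\to\R^d$ be smooth and periodic. For $X\in H^1(\R^d)$, set
\[
\cD=\int_{\R^d}|\Phi^{1/2}(\opp-u)X|^2+\hbar^2G|X|^2.
\]
Then for any function $W\geq0$ and any $r\in(1,\infty]$,
\[
\int W\rho_X\leq C_d\,\cD+C_{d,r}\|\gam_X\|_{\cL^r}\Big(\int\frac{W^{r'+d/2}}{\sqrt{\det\Phi}}\Big)^{1/r'}.
\]
\end{lem}

\begin{proof}
Equip the cone of positive definite matrices with the Riemannian metric $\tr((\sA^{-1}\mathrm d\sA)^2)$. It is a homogeneous space, and its distance is the Euclidean norm of the logarithms of the eigenvalues of $\sA^{-1}\mathsf B$. We write $\mathrm d\sA$ for its volume and define
\[
\chi_\sA(x)=c_d\,\big(1-\operatorname{dist}(\sA,\Phi(x))\big)_+.
\]
By homogeneity, we can choose $c_d$ so that $\int\chi_\sA(x)^2\dd\sA=1$ for all $x$, and $\int\mathbf 1_{\chi_\sA(x)>0}\dd\sA$ is a constant depending only on $d$. Where $\chi_\sA>0$, the matrices $\sA$ and $\Phi$ are comparable up to a factor $3$, and $|\partial_e\chi_\sA|^2\leq c_d^2\tr(B_e^2)$. Therefore
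\begin{equation}\label{eq:IMS}
\int\|\sA^{1/2}(\opp-u)\chi_\sA X\|_{L^2}^2\dd\sA\leq C\,\cD.
\end{equation}

The magnetic Lieb--Thirring inequality (see \cite[Chapter~4]{LiS}) states that
\[
\Tr(|\opp-u|^2-W)_-^{r'}\leq Ch^{-d}\int W^{r'+d/2},
\]
with $C$ independent of $u$. After a linear change of variables, it shows that the operator $H_\sA=(\opp-u)\cdot\sA(\opp-u)-W\mathbf 1_{\chi_\sA>0}$ satisfies
\[
\int\|(H_\sA)_-\|_{r'}^{r'}\dd\sA\leq Ch^{-d}\int\frac{W^{r'+d/2}}{\sqrt{\det\Phi}}.
\]
Let $\gam_\sA=\chi_\sA\gam_X\chi_\sA$. For finite $r$, the Araki--Lieb--Thirring inequality \cite{Ar} gives $\Tr\gam_\sA^r\leq\Tr(\chi_\sA^{2r}\gam_X^r)$, so that $\int\|\gam_\sA\|_r^r\dd\sA\leq C\|\gam_X\|_r^r$. For $r=\infty$, we simply have $\|\gam_\sA\|_\infty\leq C\|\gam_X\|_\infty$. Finally,
\[
\int W\chi_\sA^2\rho_X\leq\|\sA^{1/2}(\opp-u)\chi_\sA X\|_{L^2}^2+\|(H_\sA)_-\|_{r'}\|\gam_\sA\|_r.
\]
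We integrate in $\sA$ and conclude by \eqref{eq:IMS} and H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:CI}]
We may assume that $\fm>0$. Note that $\|X(t)\|_{L^2}^2\leq\fm$ on $I$.

\step{1. Removal of the mass source}
Let $g_0$ be the positive Gaussian such that convolution by $g_0^2$ is the operator $e^{-|\opp|^2/Q^2}$, and let $g(t)=e^{-itH_0/\hbar}g_0$. Then $\|g\|_{L^2}=1$, $\|\opp g\|_{L^2}\leq CQ$ and $J_g(0)=0$. Since $\sigma$ has momenta in $\{|\xi|\leq4Q\}$, the function
\[
\tilde\sigma=e^{|\opp|^2/Q^2}\chi(\opp/4Q)\,\sigma
\]
satisfies $\tilde\sigma*g_0^2=\sigma$ and $\|\tilde\sigma\|_{L^1}\leq C\|\sigma\|_{L^1}$. We define
\[
(\rho_1,J_1,S_1)(t)=\int_I\big(|\tilde\sigma(s)|-\mathbf 1_{s<t}\,\tilde\sigma(s)\big)*(\rho_g,J_g,S_g)(t-s)\dd s.
\]
This is a superposition of free waves with nonnegative weights. It solves \eqref{eq:laws} with mass source $-\sigma$ and no force.

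Let $\ell>0$ and $\TT=\R^d/(\ell\mathbb Z)^d$. We periodize $(\rho_X+\rho_1,J_X+J_1,S_X+S_1)$ by summing over $(\ell\mathbb Z)^d$, and we add the constant $\fm\ell^{-d}$ to the density. The result $(\bar\rho,\bar J,\bar S)$ is $C^1$ in time with values in $C^\infty(\TT)$, because the terms we sum lie in $C^1(I,W^{k,1})$ for every $k$. It solves \eqref{eq:laws} with no mass source, and with the periodization $\bar F$ of $F$ as force. Moreover $\bar\rho>0$, the mass $\bar\fm=\int_\TT\bar\rho$ is constant, and
\[
\bar\fm\leq C\fm,\qquad\int_\TT|\bar J|\leq CQ\fm,\qquad\int_\TT\tr\bar S\leq CQ^2\fm.
\]

\step{2. The multiplier}
For each $t$, there is a unique smooth function $\varphi$ on $\TT$ with mean zero such that
\[
\Phi:=\mathrm{Id}+\nabla^2\varphi>0,\qquad\det\Phi=\ell^d\bar\rho/\bar\fm,
\]
see \cite{Li,CE}. It is $C^1$ in time by the implicit function theorem, since the linearized operator $\dv(\det\Phi\,\Phi^{-1}\nabla\,\cdot)$ is invertible between H\"older spaces of functions with mean zero. Periodicity and $\partial_a^2\varphi>-1$ give $|\partial_a\varphi|\leq\ell$.

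Set $u=\bar J/\bar\rho$, $v=\frac\hbar2\nabla\ln\bar\rho$ and $\Pi=\bar S-\bar\rho\,u\otimes u-\bar\rho\,v\otimes v$. Then
\[
\bar S-\tfrac{\hbar^2}4\nabla^2\bar\rho=\bar\rho\,u\otimes u+\Pi-\tfrac{\hbar^2}4\bar\rho\,\nabla^2\ln\bar\rho.
\]
With $\dot\varphi=\partial_t\varphi$, the functional $\mathcal A=\int_\TT\nabla\varphi\cdot\bar J$ therefore satisfies
\begin{multline}\label{eq:dA}
\mathcal A'=\int_\TT\bar\rho\,(u\cdot\nabla\dot\varphi+u\cdot\Phi u)+\int_\TT\Phi:\Pi-\frac{\hbar^2}4\int_\TT\bar\rho\,\Phi:\nabla^2\ln\bar\rho\\
-\int_\TT\tr\bar S+\int_\TT\nabla\varphi\cdot\bar F.
\end{multline}

Differentiating the Monge--Amp\`ere equation gives $\partial_t\bar\rho=\dv(\bar\rho\,\Phi^{-1}\nabla\dot\varphi)$. Hence $\int\bar\rho\,\nabla\dot\varphi\cdot(u+\Phi^{-1}\nabla\dot\varphi)=0$, and the first integral in \eqref{eq:dA} equals
\[
\int_\TT\bar\rho\,|\Phi^{1/2}u+\Phi^{-1/2}\nabla\dot\varphi|^2\geq0.
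\]

For the second integral, we use that any function $Y$ satisfies
\[
|\Phi^{1/2}(\opp-u+iv)Y|^2=\Phi:\big(S_Y-2u\otimes J_Y+(u\otimes u+v\otimes v)\rho_Y-\hbar\,v\otimes\nabla\rho_Y\big).
\]
The right-hand side is linear in $(\rho_Y,J_Y,S_Y)$, and it equals $\Phi:\Pi$ when this triple is replaced by $(\bar\rho,\bar J,\bar S)$. The free waves and the constant background give nonnegative contributions. Thus
\[
\int_\TT\Phi:\Pi\geq\int_{\R^d}|\Phi^{1/2}(\opp-u+iv)X|^2.
\]

By Lemma~\ref{lem:Bohm}, the third term in \eqref{eq:dA} is at least $\frac{\hbar^2}4\int_{\R^d}G|X|^2$, and $|\Phi^{1/2}v|^2\leq d\hbar^2G/4$. The second and third terms together are therefore at least $c\,\cD$, with $\cD$ as in Lemma~\ref{lem:LT}. Since $|\mathcal A|\leq C\ell Q\fm$, integrating \eqref{eq:dA} gives
\begin{equation}\label{eq:intD}
\int_I\cD\dd t\leq C\ell Q\fm+C|I|Q^2\fm.
\end{equation}

\step{3. Conclusion}
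Fix $t$, and let $y=\int\rho_X^q$. We apply Lemma~\ref{lem:LT} with $W=\ell\lambda\rho_X^{q-1}$, where $\lambda>0$. Since $\det\Phi\geq\ell^d\rho_X/\bar\fm$ and $(q-1)(r'+\frac d2)=q+\frac12$, we get
\[
\lambda y\leq C\,\cD/\ell+C\lambda\,\|\gam_X\|_{\cL^r}\big(\lambda^{d/2}\fm^{1/2}y\big)^{1/r'}.
\]
We choose $\lambda$ so that the last term equals $\lambda y/2$. This gives
\[
\|\rho_X\|_{L^q}^{3q'/d}=y^{(2r'+d-2)/d}\leq C\,\fm^{1/d}\,\|\gam_X\|_{\cL^r}^{2r'/d}\,\cD/\ell.
\]
It remains to integrate in time, use \eqref{eq:intD} and let $\ell\to\infty$.
\end{proof}

\section{Propagation of moments}

In Sections~\ref{sec:prelim} and~\ref{sec:moments} we assume the hypotheses of Theorem~\ref{th:moments}. The constants hidden in $\lesssim$ depend only on $d$, $\fb$, $K$, $C_0$ and the order of the moments involved.

\subsection{Multilinear estimates}\label{sec:prelim}

Let $q_0=(2\fb)'$ and $q_1=(\fb^*)'$. The condition $\frac d3\leq\fb\leq\frac d2$ gives $q_0\leq q_1\leq\frac d{d-2}$. We use the notation
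\[
\|X\|_*=\|X\|_{L^2}+\|X\|_{L^{2q_0}},\qquad\|X\|_\sharp=\|X\|_{L^2}+\|X\|_{L^{2q_1}},
\]
and $\cK(g_1,g_2)=\int(K*g_1)\,g_2$, which is symmetric.

\begin{lem}\label{lem:tri}
Let $Z=(K*\ip{X_1}{X_2})X_3$. For each $j\in\{1,2,3\}$,
\[
\|Z\|_{L^2}\lesssim\|X_j\|_{L^2}\prod_{l\neq j}\|X_l\|_\sharp,\qquad\|Z\|_*\lesssim\|X_j\|_*\prod_{l\neq j}\|X_l\|_\sharp.
\]
\end{lem}

\begin{proof}
For $j=3$, use $\|K*\ip{X_1}{X_2}\|_{L^\infty}\lesssim\|X_1\|_\sharp\|X_2\|_\sharp$. For $j=1$, let $2\leq s\leq2q_1$. By H\"older's and Young's inequalities, the $L^{\fb^*}$ part of $K$ contributes at most $C\|X_1\|_{L^s}\|X_2\|_{L^{2q_1}}\|X_3\|_{L^{2q_1}}$ to $\|Z\|_{L^s}$. The bounded part contributes at most $C\|X_1\|_{L^2}\|X_2\|_{L^2}\|X_3\|_{L^s}$. The case $j=2$ is the same.
\end{proof}

By the spectral theorem, $\op^\init=\gam_{\Psi^\init}$ for some $\Psi^\init\in H^1(\R^d,\ell^2)$. The \ref{eq:H} equation then reads $\op=\gam_\Psi$ with
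\[
i\hbar\,\partial_t\Psi=(H_0+V)\Psi,\qquad V=K*|\Psi|^2.
\]
By Lemma~\ref{lem:tri} and Sobolev's inequality, the nonlinearity is locally Lipschitz on $H^1$. The standard theory \cite{Caz} gives a unique maximal solution, continuous in $H^1$. It conserves the energy $\mathcal E=\frac12M_2+\frac12\cK(\rho,\rho)$ and the Schatten norms of $\op$.

We recall the kinetic interpolation inequality \cite[Theorem~6]{L19}: for $p'=r'+\frac d2$,
\[
\|\rho\|_{L^p}\leq CM_2^{d/(2p')}\|\op\|_{\cL^r}^{r'/p'}.
\]
With $r'=\fb\leq\frac d2$ and $\|\rho\|_{L^1}=1$, it gives $\|\rho\|_{L^{d'}}^2\lesssim M_2$. Since $\fb^*\geq\frac d2$, the potential $K$ is the sum of a bounded function and a function with arbitrarily small $L^{d/2}$ norm. Hence $|\cK(\rho,\rho)|\leq\frac12M_2+C$, the solution is global, and
\begin{equation}\label{eq:M2}
M_2(t)\lesssim1\qquad\text{for all }t\geq0.
\end{equation}

From now on, $P$ and $Q$ denote elements of $\{1,2,4,\dots\}$. We set $\Psi_{\leq Q}=\chi(\opp/Q)\Psi$, with the convention $\Psi_{\leq\lambda}=0$ if $\lambda<1$, and
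\[
\Psi_{>Q}=\Psi-\Psi_{\leq Q},\qquad\Psi_Q=\Psi_{\leq Q}-\Psi_{\leq Q/2}=:\chi_Q\Psi,\qquad m_Q=\|\Psi_Q\|_{L^2}^2.
\]
Then $1+M_n$ is comparable to $\sum_QQ^nm_Q$.

The Kato--Seiler--Simon inequality \cite[Theorem~4.1]{Si} gives, for $W\geq0$,
\[
\|W^{1/2}\chi(\opp/P)\|_{2\fb}^2\leq C(P/h)^{d/\fb}\|W\|_{L^\fb}.
\]
By duality, we deduce
\begin{equation}\label{eq:Pauli}
\||\Psi_{\leq P}|^2\|_{L^{\fb'}}\lesssim P^{d/\fb}\leq P^3.
\end{equation}
Interpolating with $m_P\lesssim P^{-2}$ gives $\|\Psi_P\|_{L^{2q_1}}^2\lesssim P^{d/\fb^*-2\fb/d}\leq P^{4/3}$, and so
\begin{equation}\label{eq:sharp}
\|\Psi_{\leq P}\|_\sharp\lesssim P^{2/3}.
\end{equation}

We measure interactions by the quantity $N(X,Y)\geq0$ defined by
\[
N(X,Y)^2=\sup\Big\{\iint|\mathsf k(x-y)|\,|X(x)|^2|Y(y)|^2\dd x\dd y\ :\ \|\mathsf k\|_{L^\fb+L^\infty}\leq1\Big\}.
\]
It is symmetric. In each argument separately, it is a translation invariant seminorm. The Cauchy--Schwarz inequality gives
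\begin{multline}\label{eq:CS}
\iint|\mathsf k(x-y)|\,(|X_1||X_2|)(x)\,(|X_3||X_4|)(y)\dd x\dd y\\
\leq\|\mathsf k\|_{L^\fb+L^\infty}N(X_1,X_3)N(X_2,X_4),
\end{multline}
while Young's inequality and \eqref{eq:Pauli} give
\begin{equation}\label{eq:N}
N(X,Y)\lesssim\|X\|_*\|Y\|_*,\qquad N(X,\Psi_{\leq P})\lesssim P^{3/2}\|X\|_{L^2}.
\end{equation}

A \emph{multiplier at scale $Q$} is an operator $\zeta=\zeta_0(\opp/Q)$ with $\zeta_0\in C_c^\infty$. It is the convolution by a kernel $\kappa$ with $\int|\kappa|\lesssim1$ and $\int|y||\kappa|\lesssim\hbar/Q$. In particular it is bounded on Lebesgue spaces, and $N(\zeta X,Y)\lesssim N(X,Y)$. The constants here and in the next lemma depend on the support of $\zeta_0$, and linearly on finitely many of its derivatives. We have
\begin{equation}\label{eq:zeta}
\partial_t(\zeta\Psi)=-\frac i\hbar(H_0+V)\,\zeta\Psi-iD_\zeta,\qquad D_\zeta:=\frac1\hbar[\zeta,V]\Psi.
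\end{equation}

\begin{lem}\label{lem:comm}
Let $\zeta$ be a multiplier at scale $Q$. Then
\begin{equation}\label{eq:comm1}
\int|X_4|\,\big|[\zeta,K*\ip{X_1}{X_2}]X_3\big|\lesssim\frac\hbar Q\,N(X_4,X_1)N(X_3,X_2).
\end{equation}
Assume moreover that $Q<2^{10}$ or that $\zeta_0$ is constant on $\{|\xi|\leq2^{-7}\}$, and let $R_Q=\Psi_{>2^{-10}Q}$. Then
\begin{equation}\label{eq:comm2}
\int|Z||D_\zeta|\lesssim Q^{-1}N(Z,\Psi)N(R_Q,\Psi),
\end{equation}
and $\|D_\zeta\|_{L^2}\leq C_\hbar\|R_Q\|_{L^2}$, where $C_\hbar$ depends on $\hbar$ but not on $Q$ or $t$.
\end{lem}

\begin{proof}
For $W=K*\ip{X_1}{X_2}$, we have
\[
|[\zeta,W]X_3(x)|\leq\int_0^1\!\!\int|y||\kappa(y)|\,|\nabla W(x-sy)|\,|X_3(x-y)|\dd y\dd s.
\]
Inequality \eqref{eq:comm1} then follows from \eqref{eq:CS} and translation invariance.

Let $L_Q=\Psi-R_Q$. If $Q<2^{10}$, then $L_Q=0$. Otherwise, $L_Q$ and $(K*|L_Q|^2)L_Q$ have momenta in $\{|\xi|\leq2^{-7}Q\}$. In both cases $[\zeta,K*|L_Q|^2]L_Q=0$, so that
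\[
\hbar D_\zeta=[\zeta,V]R_Q+[\zeta,K*\ip{R_Q}{\Psi+L_Q}]L_Q.
\]
Applying \eqref{eq:comm1} to these two terms gives \eqref{eq:comm2}. Applying instead Lemma~\ref{lem:tri}, Sobolev's inequality and \eqref{eq:M2} gives the last bound.
\end{proof}

\subsection{Boundedness of velocity moments}\label{sec:moments}

We will show that a bound on $M_k$ controls the variation of a moment of slightly higher order. Fix $k\geq2$ and define
\begin{gather*}
\nu=\max\big(k-\tfrac12,\tfrac{6k}7\big),\qquad\eta=k-\nu=\min\big(\tfrac12,\tfrac\nu6\big),\qquad\omega=\tfrac{2\nu}3-\tfrac12,\\
\eps=\tfrac1{10k},\qquad\theta=\tfrac{1+\eta}3-\eps,\qquad\beta=\nu-1+3\eps.
\end{gather*}
Then $\omega>\frac12$, $0<\theta<\frac12$, and
\begin{equation}\label{eq:exp}
k-3\theta=\beta,\qquad\omega(1+\theta)\geq\beta.
\end{equation}
To check the inequality, write
\[
\omega(1+\theta)-\beta=\frac{\eta(4\nu-3)-2\nu+6}{18}-(\omega+3)\eps.
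\]
The fraction equals $\frac14$ if $\eta=\frac12$. If $\eta=\frac\nu6$, it equals $\frac1{18}(\frac23\nu^2-\frac52\nu+6)\geq\frac15$. On the other hand $\omega+3\leq2k$, so $(\omega+3)\eps\leq\frac15$.

We consider an interval $I=[t_0,t_0+\tau]$ with $\tau\leq1$, and a number $A\geq1$ such that
\begin{equation}\label{eq:A}
m_Q(t)\leq AQ^{-k}\qquad\text{for all }Q\text{ and all }t\in I.
\end{equation}
We write $\|Z\|_{L^4_*}=(\int_I\|Z\|_*^4)^{1/4}$ and
\[
\tn Z=Q^{k/2}\|Z\|_{L^\infty(I,L^2)}+Q^{\omega/2}\|Z\|_{L^4_*}.
\]

\subsubsection{Short time estimate}

\begin{prop}\label{prop:short}
There is $c>0$, independent of $\hbar$, such that if \eqref{eq:A} holds and $\tau\leq cA^{-12}$, then for all $Q$ and all $Z$,
\begin{align}
\tn{\Psi_Q}+\tn{R_Q}&\lesssim A^{1/2},\label{eq:s1}\\
\|N(Z,\Psi)\|_{L^2(I)}&\lesssim Q^{-\beta/2}\,\tn Z.\label{eq:s2}
\end{align}
\end{prop}

\begin{proof}
Let $\sigma$, $F$ and $\fm_Q$ be the quantities of Proposition~\ref{prop:CI} for $X=\Psi_Q$. We apply \eqref{eq:zeta} with $\zeta=\chi_Q$ and $\zeta=\opp_a\chi_Q$. The terms containing $V$ cancel, and we get
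\begin{equation}\label{eq:sources}
\sigma=2\ip{\Psi_Q}{-iD_{\chi_Q}},\qquad F_a=\ip{-iD_{\chi_Q}}{\opp_a\Psi_Q}+\ip{\Psi_Q}{-iD_{\opp_a\chi_Q}}.
\end{equation}
Lemma~\ref{lem:comm} applies to $\chi_Q$ and to $Q^{-1}\opp_a\chi_Q$. Its last bound shows that
\[
\|\sigma(t)\|_{L^1}+Q^{-1}\|F(t)\|_{L^1}\leq C_\hbar AQ^{-k}.
\]
Since $\nu\leq k$, the quantity
\[
B=A+\sup_QQ^\nu\fm_Q
\]
is finite and continuous in $\tau$. It is at most $2A$ when $\tau=0$.

\step{1. Space-time bounds}
We apply Proposition~\ref{prop:CI} with $r'=\fb$. Note that $\|\gam_{\Psi_Q}\|_{\cL^{\fb'}}\leq C_0$, and that $6\fb-3q'=4\fb-d-1\geq0$. Interpolation between $L^1$ and $L^q$ therefore gives
\[
\int_I\||\Psi_Q|^2\|_{L^{q_0}}^{6\fb/d}\dd t\leq\fm_Q^{(4\fb-d-1)/d}\int_I\||\Psi_Q|^2\|_{L^q}^{3q'/d}\dd t\lesssim Q\,\fm_Q^{4\fb/d}.
\]
As $6\fb/d\geq2$, $\tau\leq1$ and $m_Q\leq\min(1,\fm_Q)$, we obtain
\[
\|\Psi_Q\|_{L^4_*}^4\lesssim Q\,\fm_Q^{4/3}\leq B^{4/3}Q^{-2\omega}.
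\]
Summing geometric series, we deduce
\begin{equation}\label{eq:B1}
\tn{\Psi_Q}+\tn{R_Q}\lesssim B^{1/2},\qquad\|\Psi_{>P}\|_{L^4_*}\lesssim B^{1/2}P^{-\omega/2}.
\end{equation}

\step{2. Continuity argument}
We write $\Psi=\Psi_{\leq P}+\Psi_{>P}$ with $P$ comparable to $\tau^{-1/6}Q^\theta$. By \eqref{eq:N}, \eqref{eq:B1} and \eqref{eq:exp},
\begin{equation}\label{eq:B2}
\begin{aligned}
\|N(Z,\Psi)\|_{L^2(I)}&\lesssim\big(\tau^{1/2}P^{3/2}Q^{-k/2}+B^{1/2}(PQ)^{-\omega/2}\big)\tn Z\\
&\lesssim\tau^{1/24}B^{1/2}Q^{-\beta/2}\,\tn Z.
\end{aligned}
\end{equation}
Together with \eqref{eq:sources} and \eqref{eq:comm2}, this gives
\[
\fm_Q\leq AQ^{-k}+\frac CQ\int_IN(\Psi_Q,\Psi)N(R_Q,\Psi)\dd t\leq AQ^{-k}+C\tau^{1/12}B^2Q^{-1-\beta}.
\]
Since $1+\beta\geq\nu$, we have $B\leq2A+C\tau^{1/12}B^2$. By continuity, $B\leq3A$ as long as $\tau\leq cA^{-12}$. The result now follows from \eqref{eq:B1} and \eqref{eq:B2}.
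\end{proof}

\subsubsection{Normal form}
The previous proof bounds the variation of $m_Q$ only by $Q^{-\nu}$, which is weaker than \eqref{eq:A}. To improve on \eqref{eq:A}, we use that a slowly varying potential does little work on fast particles.

\begin{prop}\label{prop:NF}
Under the hypotheses of Proposition~\ref{prop:short}, for all $Q$ and all $t\in I$,
\[
|m_Q(t)-m_Q(t_0)|\lesssim A^2Q^{-k-5\eps/4}.
\]
\end{prop}

\begin{proof}
Since $m_Q\leq1$, we may assume that $Q\geq2^{10}$. Let $w=\chi_Q^2$ and
\[
L=\Psi_{\leq2^{-7}Q},\qquad R=\Psi-L,\qquad Y=\Psi_{\leq4Q}-\Psi_{\leq Q/8}.
\]
Thus $L$ has momenta in $\{|\xi|\leq Q/64\}$ and $Y$ has momenta in $\{Q/8\leq|\xi|\leq8Q\}$. The function $R-Y$ has no momenta in $\{Q/4\leq|\xi|\leq4Q\}$, and $w\Psi=wR=wY$. By \eqref{eq:s1}, we have $\tn R+\tn Y\lesssim A^{1/2}$.

\step{1. The main term}
The equation gives $\hbar\,m_Q'=2\cK(|\Psi|^2,\ip{iw\Psi}\Psi)$. We expand $\Psi=L+R$ and introduce the symmetric bilinear form
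\[
\cB(X,X')=\cK(|L|^2,\ip X{X'})+2\cK(\ip LX,\ip L{X'}).
\]
Since $w$ is supported in $\{Q/2\leq|\xi|\leq2Q\}$, the supports in momentum show that $\cK(|L|^2,\ip{iwY}L)=0$ and $\cB(iwY,R)=\cB(iwY,Y)$. Hence
\begin{equation}\label{eq:dm}
\hbar\,m_Q'=2\cB(iwY,Y)+2\mathcal R,
\end{equation}
where
\[
\mathcal R=\cK(|R|^2,\ip{iw\Psi}\Psi)+2\cK(\ip LR,\ip{iwR}R).
\]
For a real function $W$, we have $2\int W\ip{iwX}X=\int\ip X{-i[w,W]X}$, and this vanishes for $X=L$. Each remaining term therefore has a factor $R$ outside the potential, and \eqref{eq:comm1} gives $|\mathcal R|\lesssim\frac\hbar QN(R,R)N(R,\Psi)$. By \eqref{eq:N} and \eqref{eq:s2},
\begin{equation}\label{eq:e1}
\frac1\hbar\int_I|\mathcal R|\dd t\lesssim A^2Q^{-1-\omega-\beta/2}.
\end{equation}

\step{2. The correction}
We can write $w=w_0(H_0/Q^2)$, where $w_0\in C_c^\infty((0,\infty))$ does not depend on $Q$. By Fourier inversion, $w_0(\lambda)=\int_0^\infty g(s)\sin(s\lambda)\dd s$ for some rapidly decreasing function $g$. Setting $Y_s=e^{-isH_0/Q^2}Y$, we have
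\[
2iwY=\int_0^\infty g(s)\,(Y_{-s}-Y_s)\dd s.
\]
We define
\[
\cC=Q^{-2}\int_0^\infty g(s)\int_0^s\cB(Y_{s'},Y_{s'-s})\dd s'\dd s.
\]
Each of the factors $L$, $Y_{s'}$ and $Y_{s'-s}$ has the form $\zeta\Psi$, with $\zeta$ as in the second part of Lemma~\ref{lem:comm}. The associated constants grow polynomially in $s$. They are absorbed by $g$, and we omit them.

By \eqref{eq:sharp}, each factor is bounded by $CQ^{2/3}$ in the norm $\|\cdot\|_\sharp$. Lemma~\ref{lem:tri} then gives
\begin{equation}\label{eq:e2}
|\cC(t)|\lesssim Q^{-2}Q^{4/3}\|Y\|_{L^2}^2\lesssim AQ^{-k-2/3}.
\end{equation}

\step{3. Derivative of the correction}
We differentiate the four factors in $\cB$ using \eqref{eq:zeta}. The terms $-\frac i\hbar V\zeta\Psi$ cancel inside each scalar product. Three types of terms remain.

\emph{(a) $H_0$ acts on a factor $Y$.} Since $-iH_0Y_s=Q^2\partial_sY_s$, the total contribution of these terms to $\hbar\,\cC'$ is
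\[
\int_0^\infty g(s)\big(\cB(Y_s,Y)-\cB(Y,Y_{-s})\big)\dd s=-2\cB(iwY,Y).
\]
This cancels the main term in \eqref{eq:dm}.

\emph{(b) $H_0$ acts on a factor $L$.} In the first part of $\cB$, we use $2\ip L{-\frac i\hbar H_0L}=-\dv\ip L{\opp L}$ and put the derivative on $K$.

In the second part, the terms have the form $\frac1\hbar\cK(\ip{-iH_0L}{Y_{s_1}},\ip L{Y_{s_2}})$. The function $\ip L{Y_{s_2}}$ has momenta in $\{|\xi|\geq Q/16\}$, so we may replace $K$ by $K-\chi(32\opp/Q)K$. By \eqref{eq:K}, the norm of this kernel in $L^\fb+L^\infty$ is at most $C\hbar/Q$. Moreover $N(H_0L,Y)\lesssim QN(\opp L,Y)$.

In both cases, \eqref{eq:CS} bounds the contribution to $\cC'$ by
\[
CQ^{-2}N(\opp L,Y)N(Y,\Psi).
\]
To estimate the first factor, take $P$ comparable to $Q^\theta$. By \eqref{eq:N}, \eqref{eq:s1} and \eqref{eq:exp},
\begin{align*}
\|N(\opp L,Y)\|_{L^2(I)}&\lesssim P^{5/2}\|Y\|_{L^\infty(I,L^2)}+\sum_{P<P_1\leq Q}P_1\|\Psi_{P_1}\|_{L^4_*}\|Y\|_{L^4_*}\\
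&\lesssim A\,\big(Q^{\theta-\beta/2}+Q^{1-\omega}\big)\ln Q,
\end{align*}
where $P_1$ is dyadic. With \eqref{eq:s2}, the terms of type (b) thus contribute to $\int_I|\cC'|$ at most
\begin{equation}\label{eq:e3}
CA^2\big(Q^{-2+\theta-\beta}+Q^{-1-\omega-\beta/2}\big)\ln Q.
\end{equation}

\emph{(c) One factor is replaced by $-iD_\zeta$.} Such a term has the form $Q^{-2}\int\ip{-iD_\zeta}Z$, where $Z=(K*\ip{X_1}{X_2})X_3$ is built from the three other factors. At least one of these is a factor $Y$, so Lemma~\ref{lem:tri} gives $\tn Z\lesssim Q^{4/3}A^{1/2}$. By \eqref{eq:comm2} and \eqref{eq:s2}, these terms contribute to $\int_I|\cC'|$ at most
\begin{equation}\label{eq:e4}
CQ^{-3}\|N(Z,\Psi)\|_{L^2(I)}\|N(R_Q,\Psi)\|_{L^2(I)}\lesssim AQ^{-5/3-\beta}.
\end{equation}

\step{4. Conclusion}
The variation of $m_Q+\cC$ on $I$ is bounded by the sum of \eqref{eq:e1}, \eqref{eq:e3} and \eqref{eq:e4}, and $\cC$ itself is bounded by \eqref{eq:e2}. Since $\frac{7\nu}6\geq k$, $\nu+\frac12\geq k$ and $\theta<\frac12$, the exponents satisfy
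\[
1+\omega+\tfrac\beta2=\tfrac{7\nu}6+\tfrac{3\eps}2\geq k+\tfrac{3\eps}2,\qquad2-\theta+\beta\geq k+3\eps,\qquad\tfrac53+\beta\geq k+3\eps.
\]
This proves the result.
\end{proof}

\subsubsection{Global estimate}

\begin{proof}[Proof of Theorem~\ref{th:moments}]
By \eqref{eq:M2}, the bound \eqref{eq:Mn} holds at order $2$, with $c_2=0$. Assume that it holds at some order $k\in[2,n)$, and let $k_1=\min(n,k+\frac1{10n})$, so that $k_1\leq k+\eps$.

Fix $T>0$. Condition \eqref{eq:A} holds on $[0,T]$ with $A=C\wt T^{c_k}$. We cut $[0,T]$ into at most $C\wt TA^{12}$ intervals of length at most $cA^{-12}$, and we apply Proposition~\ref{prop:NF} on each of them. This gives
\[
m_Q(T)\leq m_Q(0)+C\wt TA^{14}Q^{-k-5\eps/4}.
\]
Multiplying by $Q^{k_1}$ and summing over $Q$, we get $M_{k_1}(T)\lesssim\wt T^{1+14c_k}$. After finitely many steps we reach the order $n$.

For $k=2$, the constant $A$ does not depend on time. Summing \eqref{eq:s1} over $Q$ gives $\|\Psi\|_{L^4_*}\lesssim1$ on every interval of a fixed small length, which proves \eqref{eq:L2}.
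\end{proof}

\subsection{Classical case}\label{sec:classical}

Let $|z\rangle$ be the Gaussian coherent state centered at $z\in\R^{2d}$. The Toeplitz operator of $f^\init$ is $\int f^\init(z)\,|z\rangle\langle z|\dd z$.

\begin{proof}[Proof of Proposition~\ref{prop:classical}]
We take this operator as initial datum. It is bounded by $h^d\|f^\init\|_{L^\infty}$, and it satisfies the hypotheses of Theorem~\ref{th:moments} uniformly in $\hbar$. The Wigner transforms $f_\hbar$ of the solutions are bounded in $L^\infty(\R_+,L^2)$. Along a subsequence, they converge weakly to some $f$. The Husimi transforms are nonnegative and have the same limit \cite{LPa}, so $f\geq0$ and $f$ inherits the bound \eqref{eq:Mn}.

By \eqref{eq:M2} and the continuity equation, the densities $\rho_\hbar$ are tight and equicontinuous in time for the narrow topology. They are also bounded in $L^{d'}$. Along a further subsequence, $\rho_\hbar(t)$ thus converges weakly in $L^1$ for every $t$, and the limit is $\rho_f(t)$ by \eqref{eq:M2}.

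Write $\nabla K=\mathsf k_1+\mathsf k_2$, with $\mathsf k_1$ arbitrarily small in $L^\fb$ and $\mathsf k_2$ bounded. Then $\mathsf k_2*\rho_\hbar$ converges pointwise and boundedly. By \eqref{eq:L2}, $\mathsf k_1*\rho_\hbar$ is uniformly small in $L^2_{\rm loc}(\R_+,L^{2\fb})$. Hence $E_\hbar=-\nabla K*\rho_\hbar$ converges to $E_f$ in $L^2_{\rm loc}(\R_+\times\R^d)$.

Now test the Wigner equation against a function $\phi$ whose Fourier transform $\hat\phi(t,x,y)$ in the variable $\xi$ is smooth and compactly supported. The force term is $\int f_\hbar\Theta_\hbar$, where
\[
\hat\Theta_\hbar=iy\cdot\int_{-1/2}^{1/2}E_\hbar(t,x+s\hbar y)\dd s\ \hat\phi.
\]
Thus $\Theta_\hbar\to E_f\cdot\nabla_\xi\phi$ strongly in $L^2$, and we can pass to the limit. By density of these test functions, $f$ solves the \ref{eq:V} equation with initial datum $f^\init$.
\end{proof}

\subsection{Application to the semiclassical limit}

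\begin{proof}[Proof of Theorem~\ref{th:limit}]
The hypotheses of Theorem~\ref{th:moments} hold with $\fb=1$. We may assume that $\alpha\leq4$. The constants $C$ and $c$ may increase from line to line.

\step{1. Bound on the densities}
Let $3<s<(n+3)/3$. By \eqref{eq:Mn} and \eqref{eq:Pauli},
\[
\|\Psi_Q\|_{L^{2s}}^2\leq C\wt t^c\,Q^{3-(n+3)/s}.
\]
Summing over $Q$, we get $\|\rho\|_{L^s}\leq C\wt t^c$. Therefore
\[
\|V\|_{L^\infty}+\|\nabla V\|_{L^\infty}+\|\Delta V\|_{L^3}\leq C\wt t^c.
\]
Let $U=U(t)$ be the unitary propagator of $H_0+V$. We have $[\opp,V]=-i\hbar\nabla V$. Moreover, by Sobolev's inequality $\hbar\|\psi\|_{L^6}\leq C\|\opp\psi\|_{L^2}$,
\[
\frac1\hbar\big\|[|\opp|^2,V]\psi\big\|_{L^2}\leq C\big(\|\nabla V\|_{L^\infty}+\|\Delta V\|_{L^3}\big)\|\opp\psi\|_{L^2}.
\]
Applying Duhamel's formula first to $\opp U\psi$ and then to $|\opp|^2U\psi$, we obtain $\|\wt\opp^2U\wt\opp^{-2}\|_\infty\leq C\wt t^c$. By complex interpolation, the same bound holds for $\wt\opp^{\alpha/2}U\wt\opp^{-\alpha/2}$. Hence
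\[
\op(t)=U\op^\init U^*\leq C\wt t^c\,h^3\wt\opp^{-\alpha},
\]
and so $\rho(t,x)\leq C\wt t^c\int\wt\xi^{-\alpha}\dd\xi$.

The Toeplitz operator of $f^\init$ is bounded by $Ch^3\wt\opp^{-\alpha}$, so this estimate also applies to the densities $\rho_\hbar$ of Section~\ref{sec:classical}. It passes to their limit $\rho_f$, which proves \eqref{eq:rho}.

\step{2. Stability}
Let $E=-\nabla V$, $\Lambda(t)=1+\|\rho\|_{L^\infty}+\|\rho_f\|_{L^\infty}$ and $\Gamma=1+\ln_+(1/\delta)$. We use the log-Lipschitz bound on the field and Loeper's inequality \cite{Lo}, which extend from $|x|^{-1}$ to $K$ by convolution:
\begin{align}
|E_f(x)-E_f(y)|&\leq C\Lambda\,|x-y|\Big(1+\ln_+\frac1{|x-y|}\Big)\leq C\Lambda\Gamma\,(|x-y|+\delta),\label{eq:loglip}\\
\|E_f-E\|_{L^2}&\leq C\Lambda^{1/2}\,W_2(\rho_f,\rho).\label{eq:Loeper}
\end{align}
In particular, $f$ is transported by the measure preserving characteristic flow $z\mapsto(x_t,\xi_t)$.

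As in \cite{GP}, we take a coupling $\gam^\init$ of the initial data. Attaching the operator $\gam_t(z)=U\gam^\init(z)U^*$ to the point $(x_t,\xi_t)$ gives a coupling of $f(t)$ and $\op(t)$. Define
\[
\mathcal X^2=\int\Tr(|x_t-y|^2\gam_t(z))\dd z,\qquad\mathcal V^2=\int\Tr(|\xi_t-\opp|^2\gam_t(z))\dd z.
\]
Duhamel's formula and Minkowski's inequality give
\[
\mathcal X(t)\leq\mathcal X(0)+\int_0^t\mathcal V,\qquad\mathcal V(t)\leq\mathcal V(0)+\int_0^t\|E_f(x)-E(y)\|_{L^2(\pi_s)}\dd s.
\]
Here $\pi_s$ is the joint law of $(x_s,y)$. It is a coupling of $\rho_f(s)$ and $\rho(s)$ with quadratic cost $\mathcal X(s)^2$. By \eqref{eq:loglip} and \eqref{eq:Loeper}, the last norm is at most $C\Lambda\Gamma(\mathcal X+\delta)$. The quantity $\mathcal Y=\sqrt\Gamma(\mathcal X+\delta)+\mathcal V$ therefore satisfies
\[
\mathcal Y(t)\leq\mathcal Y(0)+C\sqrt\Gamma\int_0^t\Lambda\mathcal Y.
\]
Gronwall's lemma and minimization over $\gam^\init$ yield
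\[
\Wh(f(t),\op(t))\leq3\sqrt\Gamma\,\delta\,\exp\Big(C\sqrt\Gamma\int_0^t\Lambda\Big),
\]
which implies \eqref{eq:rate} by \eqref{eq:rho}. If $E_f$ is Lipschitz, we replace \eqref{eq:loglip} by the Lipschitz bound and take $\mathcal Y=\mathcal X+\mathcal V$. This gives \eqref{eq:rate2}.
\end{proof}

\end{document}
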